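\documentclass[a4paper,12pt]{amsart}
\usepackage[margin=3cm]{geometry}
\usepackage{amssymb}

\newtheorem{theorem}{Theorem}[section]
\newtheorem{lemma}[theorem]{Lemma}
\newtheorem{proposition}[theorem]{Proposition}
\theoremstyle{definition}
\newtheorem{definition}{Definition}
\newtheorem{remark}[theorem]{Remark}
\numberwithin{equation}{section}

\def\CC{\mathbb{C}}
\def\DD{\mathbb{D}}
\def\KK{\mathcal{K}}
\def\MA{\mathrm{MA}}
\def\ddb{i\partial\bar\partial}
\def\ke{K\"ahler-Einstein }
\DeclareMathOperator{\supp}{supp}
\newcommand{\ov}[1]{\overline{#1}}

\begin{document}
\title[Pseudoconvex families of K\"ahler-Einstein manifolds]{Pseudoconvex families of complete K\"ahler-Einstein manifolds}
\author{Claude}
\date{Autonomous unpublished manuscript}

\begin{abstract}
Let $p:D\to S$ be a holomorphic map from a weakly pseudoconvex manifold whose generic fibers carry complete \ke metrics of negative Ricci curvature. These metrics define a hermitian metric on the relative canonical bundle. We prove that its curvature $\rho$ is a positive current and extends across the singular fibers, with no assumption on the boundary or on the geometry of the fibers at infinity. We also show that one strongly pseudoconvex boundary point makes $\rho$ strictly positive along a whole fiber, and that $\rho$ vanishes on a holomorphic disc only if the family is a product over that disc.
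\end{abstract}

\maketitle

\section{Introduction}

Let $p:D\to S$ be a holomorphic map between complex manifolds of dimensions $n+d$ and $d$, with $n\ge1$, and put $D_y:=p^{-1}(y)$. A complex manifold is \emph{weakly pseudoconvex} if it has a smooth plurisubharmonic (psh) exhaustion function. We call $p$ a \emph{pseudoconvex family} if every point of $S$ has a neighborhood $V$ such that each compact subset of $p^{-1}(V)$ lies in a weakly pseudoconvex open subset of $p^{-1}(V)$. This holds whenever $D$ is weakly pseudoconvex, for instance Stein or a bounded strongly pseudoconvex domain in a complex manifold.

All \ke metrics in this paper are normalized by $\mathrm{Ric}(\omega)=-\omega$. Suppose that $p$ is a submersion and that each fiber has a complete \ke metric $\omega^{KE}_y=ig_{\alpha\bar\beta}\,dz^\alpha\wedge d\bar z^\beta$, which is then unique. The functions
$$
\phi:=\log\det(g_{\alpha\bar\beta})
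$$
are the local weights of a hermitian metric on $K_{D/S}$. Its curvature $\rho:=\ddb\phi$ is the \emph{variation of \ke metrics}; on $D_y$ we have $\ddb\phi=\omega_y^{KE}$. Our first result says that pseudoconvexity alone makes $\rho$ positive.

\begin{theorem}\label{T:psh}
Let $p:D\to S$ be a pseudoconvex family and a submersion. If every fiber admits a complete \ke metric, then $\phi$ is plurisubharmonic on $D$.
\end{theorem}

The weight $\phi$ need not be continuous (Remark \ref{R:Hartogs}), so we measure strict positivity by mean values. For $x\in D_y$ and $\eta\in T_yS$, define the \emph{geodesic curvature}
$$
c(\rho)(x,\eta):=\inf_\sigma\,\liminf_{\epsilon\to0}\frac1{\epsilon^2}\Big(\frac1{2\pi}\int_0^{2\pi}\phi\big(\sigma(\epsilon e^{i\vartheta})\big)\,d\vartheta-\phi(x)\Big),
$$
where $\sigma$ runs over the germs of holomorphic discs with $\sigma(0)=x$ and $(p\circ\sigma)'(0)=\eta$. If $\phi$ is $C^2$ near $x$, this is the usual geodesic curvature, and it is positive for all $\eta\ne0$ exactly when $\rho$ is positive-definite at $x$.

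\begin{theorem}\label{T:strict}
Let $p:X\to S$ be a holomorphic submersion and $D\subset X$ an open set such that $p|_D$ satisfies the hypotheses of Theorem \ref{T:psh}. Let $M$ be a component of a fiber $D_y$. Suppose that near one point $q\in\ov M\setminus M$ we have $D=\{r<0\}$ with $r$ smooth and strictly psh. Then for every $x\in M$ there is $\kappa>0$ such that $c(\rho)(x,\eta)\ge\kappa|\eta|^2$ for all $\eta\in T_yS$.
\end{theorem}

The next theorem determines the discs on which $\rho$ vanishes.

\begin{theorem}\label{T:rigid}
In the situation of Theorem \ref{T:psh}, assume that the fibers are connected, and let $\sigma:\DD\to D$ be a holomorphic disc. Then $\phi$ is harmonic along $\sigma$ if and only if the pull-back of the family by $p\circ\sigma$ is biholomorphic over $\DD$ to a product $M\times\DD$ in which $\sigma$ becomes a constant section.
\end{theorem}

Finally we allow singular fibers. If $D$ is connected and $p$ has rank $d$ somewhere, let $R$ be the divisorial part, with multiplicities, of the zero set of $p^*(ds^1\wedge\dots\wedge ds^d)$, where $s$ denotes local coordinates on $S$.

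\begin{theorem}\label{T:ext}
Let $p:D\to S$ be a pseudoconvex family, with $D$ connected and $p$ of rank $d$ at some point. Let $W\subset S$ be a locally pluripolar set containing the critical values of $p$, and suppose that $D_y$ admits a complete \ke metric for every $y\notin W$. Then $\phi$ extends uniquely from $D\setminus p^{-1}(W)$ to a psh weight on $K_{D/S}$, and $\rho\ge2\pi[R]$ on $D$.
\end{theorem}

Both Theorem \ref{T:psh} and Theorem \ref{T:ext} are proved for a canonical volume form that is defined on every complex manifold. In that form they apply to Stein manifolds $D$ with no hypothesis on the fibers (Remark \ref{R:Stein}).

For Stein families of Riemann surfaces, Theorem \ref{T:psh} is due to Kizuka \cite{Kizuka}; see Brunella \cite{Brunella} for foliations by curves. Compact fibers were treated by Schumacher \cite{Schumacher}, Tsuji \cite{Tsuji1} and P\u aun \cite{Paun}, and singular \ke metrics in proper K\"ahler families recently by Li, P\u aun, Wang and Zhou \cite{LPWZ}. Bounded pseudoconvex domains in $\CC^n\times\CC$ were treated by Choi \cite{Choi1,Choi2} and Tsuji \cite{Tsuji2}; see also \cite{CY2}.

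Two papers are closest to ours. Choi and Yoo \cite{CY1} proved that $\rho$ is positive-definite on the regular part of a smoothly bounded strongly pseudoconvex domain in a K\"ahler manifold, when the ambient metric has negative Ricci curvature on the fibers. They extended $\rho$ across the singular fibers assuming that $D$ has a complete K\"ahler metric with a uniform lower bound on the scalar curvature of the fibers. Theorem \ref{T:strict} contains their first theorem, and Theorem \ref{T:ext} removes the additional assumption from the second. Dang and T\^o \cite[Theorem 1.4]{DT} obtained positivity and extension for weakly pseudoconvex K\"ahler $D$ under three hypotheses: the fibers have locally uniformly bounded geometry; some psh weight on $K_{D/S}$ lies at bounded distance from $\phi$, locally over $S$; and, for the extension, $\phi$ is bounded above near the singular fibers. Theorems \ref{T:psh} and \ref{T:ext} need none of these, nor the K\"ahler hypothesis. A forerunner of Theorem \ref{T:rigid} is Choi's theorem \cite{Choi2} that a smooth family of strongly pseudoconvex domains in $\CC^n$, $n\ge3$, is locally trivial if its geodesic curvature vanishes identically.

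Like \cite{Tsuji2,DT}, we use Tsuji's iteration of Bergman kernels. However, we run it on relatively compact pieces of $D$ and do not prove that it converges. We only show that its upper limit is a viscosity subsolution, in the manner of Barles and Souganidis \cite{BS}. For Theorem \ref{T:strict}, the boundary asymptotics of \cite{Choi1,Choi2,CY1} are unavailable. We replace them by a convexity property, obtained by applying the positivity theorem to a family with one more parameter. For Theorem \ref{T:rigid}, we derive enough regularity to make sense of Schumacher's equation. The extension is obtained from the Schwarz lemma on the leaves of the foliation defined by $p$, a point of view taken from \cite{Brunella}.

\section{Preliminaries}

We collect here the facts on subsolutions and Bergman kernels that are used later. Psh functions are allowed to be identically $-\infty$ on a component.

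\subsection{The canonical weight}

Let $M$ be a complex manifold of dimension $n$. A \emph{weight} $u$ on $K_M$ is given in each chart by a function with values in $[-\infty,\infty)$, in such a way that $e^ud\lambda$ is independent of the chart. Here $d\lambda$ is Lebesgue measure. Weights on $mK_M$ and $K_{D/S}$ are defined similarly. Put $\MA(u):=\det(u_{\alpha\bar\beta})$. \ke metrics correspond to smooth strictly psh solutions of $\MA(u)=e^u$. On the unit ball $B$, the complete one has weight
$$
\phi_B=n\log(n+1)-(n+1)\log(1-|z|^2).
$$

\begin{definition}[cf. \cite{EGZ}]
A psh weight $u$ on $K_M$ is a \emph{subsolution} if $\MA(v)(x)\ge e^{v(x)}$ whenever $v$ is smooth near $x$, $v\ge u$ near $x$ and $v(x)=u(x)$.
\end{definition}

For families that are locally bounded above, the regularized supremum of subsolutions is a subsolution. So is the relaxed limit $\limsup^*u_k:=\lim_j(\sup_{k\ge j}u_k)^*$, and in particular a decreasing limit \cite[Lemmas 4.2 and 6.1]{CIL}. Part (a) of the next lemma is the Schwarz lemma of \cite{MY}, with its usual proof.

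\begin{lemma}\label{L:Schwarz}
Let $\phi$ be the weight of a \ke metric on a connected manifold $M$, and let $u$ be a subsolution.
\begin{itemize}
\item[(a)] If the metric is complete, then $u\le\phi$.
\item[(b)] If $u\le\phi$, then either $u<\phi$ everywhere or $u\equiv\phi$.
\end{itemize}
\end{lemma}

\begin{proof}
Put $w=u-\phi$ and $\Delta=\phi^{\bar\beta\alpha}\partial_\alpha\partial_{\bar\beta}$. If a smooth function $f$ touches $w$ from above at a point, then $\ddb(\phi+f)\ge0$ there, and the arithmetic-geometric mean inequality gives
\begin{equation}\label{E:AMGM}
\Delta f\ge n(e^{w/n}-1)\ge w
\end{equation}
at that point. Hopf's barrier argument now proves (b).

For (a), let $\ell$ be the distance from a point $o$ and put $f=-2n\log(1-\ell^2/R^2)$ on $\{\ell<R\}$, where $R\ge1$. By Laplacian comparison, $\Delta f\le CR^{-1}e^{f/n}$ in the sense of upper barriers. At a maximum point of $w-f$, \eqref{E:AMGM} yields $e^{(w-f)/n}\le1+C/R$. Letting $R\to\infty$ gives $w(o)\le0$.
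\end{proof}

By (a), every subsolution is at most $\phi_B$ on each coordinate ball. Hence there is a largest subsolution $\phi_M$, the \emph{canonical weight} of $M$. It is the weight of the complete \ke metric when that exists. Moreover,
\begin{equation}\label{E:monotone}
\phi_M\le\phi_{M'}\ \text{ on open sets } M'\subset M,\qquad \phi_{M_j}\downarrow\phi_M\ \text{ if open sets } M_j\uparrow M.
\end{equation}

\subsection{Smoothing of subsolutions}

\begin{definition}
We call $M$ \emph{$K$-positive} if $K_M$ has a smooth strictly psh weight near each compact subset of $M$.
\end{definition}

\ke manifolds and Stein manifolds are $K$-positive.

\begin{lemma}\label{L:smooth}
Let $u$ be a subsolution on a $K$-positive manifold $M$, let $L\subset M$ be compact and let $\epsilon>0$. Then there is a smooth subsolution $w$ near $L$ with $w\ge u-\epsilon$.
\end{lemma}

\begin{proof}
We adapt the gluing argument of \cite{BK}. Shrink $M$ so that it has a smooth strictly psh weight $\chi$. Take finitely many coordinate balls $B_i'\Subset B_i$, relatively compact in their charts, such that the $B_i'$ cover $L$. Take $\theta_i\in C_c^\infty(B_i)$ with $\theta_i\ge0$ and $\theta_i=\kappa>0$ on $B_i'$. Choosing the $\theta_i$ small, subtracting a constant from $\chi$ and shrinking $M$ again, we may assume that $\chi$ and all $\chi+\theta_i$ are subsolutions. Replacing $u$ by $\max(u,\chi)$, we may assume that $u$ is locally bounded.

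Let $u_{i,\delta}\ge u$ be the standard mollification of $u$ in the $i$-th chart. It is a subsolution. Indeed, the sup-convolution $u^a(z)=\sup_h(u(z+h)-|h|^2/a)$ is a semiconvex subsolution. By Alexandrov's theorem, the absolutely continuous part of its complex Hessian satisfies $\log\MA(u^a)\ge u^a$ almost everywhere, and the singular part is nonnegative. Since $\log\det$ is concave, the inequality passes to the mollification of $u^a$. Now let $a\to0$.

By concavity again, $w_i:=(1-\epsilon)u_{i,\delta}+\epsilon(\chi+\theta_i)$ is a smooth subsolution on $B_i$, where we assume $\epsilon<1$. For a psh function with zero Lelong numbers, the mollifications in two holomorphic charts differ by a term tending locally uniformly to zero \cite[Lemma 4]{BK}. So for small $\delta$ we have $w_i\le w_j-\epsilon\kappa/2$ on $B_j'\cap B_i\setminus\supp\theta_i$.

Therefore the regularized maximum $w$ of the $w_i$ with parameter $\nu<\epsilon\kappa/4$ \cite[I.5.18]{Demailly} is smooth on $\bigcup B_j'$. At each point, $\ddb w$ dominates a convex combination of those $\ddb w_i$ for which $w_i\ge w-3\nu$. Thus $w-3\nu$ is a subsolution. It is at least $u-C\epsilon$ with $C$ independent of $\epsilon$, which suffices.
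\end{proof}

\subsection{Bergman kernels}

For a weight $\psi$ on $mK_N$, put
$$
\KK_N(\psi)(x):=\sup\Big\{|f(x)|^2: f\in H^0(N,(m+1)K_N),\ \int_N|f|^2e^{-\psi}d\lambda\le1\Big\}.
$$
It increases with $\psi$ and decreases when $N$ grows, and $\KK_N(\psi+c)=e^c\KK_N(\psi)$. The classical formula on the ball reads
\begin{equation}\label{E:ball}
\KK_B(m\phi_B)=a_me^{(m+1)\phi_B},\qquad a_m:=\pi^{-n}\prod_{j=1}^n\Big(m+\frac j{n+1}\Big).
\end{equation}

If $N$ is weakly pseudoconvex and $v$ is a smooth strictly psh weight on $K_N$, then
\begin{equation}\label{E:Tian}
a_m^{-1}e^{-mv}\KK_N(mv)\longrightarrow\MA(v)\quad\text{locally uniformly on }N.
\end{equation}
This is the leading term of Tian's asymptotics \cite{Tian}, and we recall the reason. Near $x$ write $v=2\mathrm{Re}\,P+H(z-x)+O(|z-x|^3)$, with $P$ holomorphic and $H$ the Levi form. The mean value inequality on the $H$-ball of radius $m^{-2/5}$ gives the upper bound. For the lower bound, cut off $e^{mP}$ near $x$. Its $\bar\partial$ is exponentially small, and it is corrected by H\"ormander's estimate on the weakly pseudoconvex K\"ahler manifold $(N,\ddb v)$.

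We also need Berndtsson's theorem \cite{Berndtsson} in the following form. The derivation from the optimal extension theorem is due to Guan and Zhou \cite{GZ}.

\begin{proposition}\label{P:Berndtsson}
Let $\Omega$ be a weakly pseudoconvex K\"ahler manifold, $p:\Omega\to S$ a holomorphic submersion, and $\psi$ a locally bounded psh weight on $mK_{\Omega/S}$. Then $x\mapsto\log\KK_{\Omega_{p(x)}}(\psi)(x)$ is a psh weight on $(m+1)K_{\Omega/S}$.
\end{proposition}

\begin{proof}
Upper semicontinuity follows from Montel's theorem and Fatou's lemma, since $e^{-\psi}$ is lower semicontinuous. To test the mean value inequality on a holomorphic disc $\sigma$, pull the family back by $p\circ\sigma$. The total space remains weakly pseudoconvex and K\"ahler, so we may assume that $S$ is a disc $\DD_r$ and $\sigma$ is a section.

In this situation the optimal extension theorem \cite[Theorem 1.1]{ZZ} states that a section $f$ of $(m+1)K_{\Omega_0}$ of norm one extends to a section $F$ of $(m+1)K_{\Omega/S}$ such that the mean of $\|F|_{\Omega_t}\|^2$ over $\DD_r$ is at most one. Take $f$ extremal at $\sigma(0)$. Then average
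$$
\log\KK_{\Omega_t}(\psi)(\sigma(t))\ge\log|F(\sigma(t))|^2-\log\|F|_{\Omega_t}\|^2
$$
over $\DD_r$ and apply Jensen's inequality.
\end{proof}

\section{Variation of \ke metrics}

In this section we prove the following result, which contains Theorem \ref{T:psh}.

\begin{theorem}\label{T:general}
Let $p:D\to S$ be a pseudoconvex family and a submersion, with $K$-positive fibers. Then the weight $\phi$ on $K_{D/S}$ given by $\phi|_{D_y}=\phi_{D_y}$ is psh.
\end{theorem}

\subsection{Proof of Theorem \ref{T:general}}

The statement is local on $S$. Sublevel sets of psh exhaustions are weakly pseudoconvex. We may therefore assume that $S$ is a ball with coordinates $s$, and that $D$ is exhausted by weakly pseudoconvex open sets $\Omega_1\Subset\Omega_2\Subset\cdots$. Write $\Omega_{j,y}=\Omega_j\cap D_y$. In the next subsection we prove:

\begin{proposition}\label{P:sandwich}
For each $j$ there is a psh weight $\Phi_j$ on $K_{\Omega_j/S}$ such that
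$$
\phi_{\Omega_{j+2,y}}\le\Phi_j\le\phi_{\Omega_{j,y}}\quad\text{on }\Omega_{j,y}\text{ for every }y\in S.
$$
\end{proposition}

It follows that $\Phi_{2j}$ is a decreasing sequence. By \eqref{E:monotone} its limit is $\phi$, which is therefore psh. \qed

\subsection{The iteration}\label{S:iteration}

We prove Proposition \ref{P:sandwich}. Put $\Omega=\Omega_j$. By a \emph{product chart} we mean a chart $V\times B$ in which $p$ is the first projection and $B$ is a ball.

For $y\in S$, take a smooth weight on $K_{D_y}$ that is strictly psh near $\ov\Omega\cap D_y$, and extend it smoothly to $K_{D/S}$. By compactness it stays strictly psh along $\ov\Omega\cap D_{y'}$ for $y'$ near $y$. Patch these weights with a partition of unity on $S$ and add $C|s|^2$. For large $C$ we obtain a smooth weight $\chi$ on $K_{D/S}$ that is strictly psh near $\ov\Omega$. In particular $\Omega$ is K\"ahler.

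Define weights on $K_{\Omega/S}$ by $u_1=\chi$ and, on each fiber,
$$
u_{m+1}:=\max\Big\{\frac1{m+1}\log\frac{\KK_{\Omega_y}(mu_m)}{a_m},\ \chi-m\Big\}.
$$
By Proposition \ref{P:Berndtsson}, all $u_m$ are psh and locally bounded.

\emph{Step 1: a uniform upper bound.} Let $V\times B\Subset\Omega$ be a product chart, and put $b_m=\sup_{V\times B}(u_m-\phi_B)^+<\infty$. By \eqref{E:ball}, on $V\times B$ we have
$$
\KK_{\Omega_y}(mu_m)\le e^{mb_m}\KK_B(m\phi_B)=a_me^{mb_m+(m+1)\phi_B}.
$$
For large $m$ we also have $\chi-m\le\phi_B$, so $(m+1)b_{m+1}\le mb_m$. Thus the sequence $(u_m)$ is locally bounded above, and $\Phi_j:=\limsup^*u_m$, taken in the total space $\Omega$, is psh.

\emph{Step 2: $\Phi_j$ is a subsolution on every fiber.} Suppose that, in a product chart, a smooth $v(z)$ touches $\Phi_j(y_0,\cdot)$ from above at $z_0$, and that $\MA(v)(z_0)<e^{v(z_0)}$. We have $\ddb v(z_0)\ge0$. After replacing $v$ by $v+\epsilon|z-z_0|^2-\epsilon'$, we find concentric balls $B'\Subset B$ around $z_0$ such that $v$ is strictly psh with $\MA(v)<e^v$ on $\ov B$, and
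$$
v>\Phi_j(y_0,\cdot)\ \text{ on }\ov B\setminus B',\qquad v(z_0)<\Phi_j(y_0,z_0).
$$
By compactness there is a neighborhood $V$ of $y_0$ such that $u_m\le v$ on $V\times(\ov B\setminus B')$ for all large $m$. Put $b_m=\sup_{V\times\ov B}(u_m-v)^+$. For large $m$, \eqref{E:Tian} gives
$$
\KK_{\Omega_y}(mu_m)\le e^{mb_m}\KK_B(mv)\le a_me^{mb_m+(m+1)v}\quad\text{on }V\times B'.
$$
Again $(m+1)b_{m+1}\le mb_m$ for large $m$, so $b_m\to0$. Hence $\Phi_j(y_0,z_0)\le v(z_0)$, a contradiction. This proves $\Phi_j\le\phi_{\Omega_{j,y}}$.

\emph{Step 3: the lower bound.} Fix $y$ and $\epsilon>0$. Lemma \ref{L:smooth} gives a smooth subsolution $w\ge\phi_{\Omega_{j+2,y}}-\epsilon$ on the weakly pseudoconvex manifold $N=\Omega_{j+1,y}$. The number $\beta_m=\inf_{\Omega_y}(u_m-w)$ is finite, since $u_m\ge\chi-m$. By \eqref{E:Tian}, uniformly on $\Omega_y\Subset N$,
$$
\KK_{\Omega_y}(mu_m)\ge e^{m\beta_m}\KK_N(mw)\ge(1-o(1))\,a_me^{m\beta_m+(m+1)w}.
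$$
So $(m+1)\beta_{m+1}\ge m\beta_m-o(1)$, and summation gives $\liminf\beta_m\ge0$. Thus $\Phi_j\ge w$ on $\Omega_y$. Letting $\epsilon\to0$ finishes the proof. \qed

\begin{remark}\label{R:Hartogs}
Let $u$ be a real-valued upper semicontinuous function on $S$, and let $D=\{(z,s)\in\CC^n\times S:|z|^2<e^{-u(s)}\}$. Then $\phi=nu+\phi_B(e^{u/2}z)$. So $\phi$ is psh exactly when $u$ is, that is, when the family is pseudoconvex. Hence pseudoconvexity cannot be dropped from Theorem \ref{T:psh}, and $\phi$ can be discontinuous.
\end{remark}

\section{Positivity of the curvature form}

We prove Theorem \ref{T:strict} by moving the boundary near $q$ with an additional parameter.

\subsection{Proof of Theorem \ref{T:strict}}

We may assume that $S$ is a ball centered at $y=0$ and that each compact subset of $D$ lies in a weakly pseudoconvex open subset of $D$. Let $U\Subset X$ be a coordinate ball around $q$ such that $r$ is strictly psh and defines $D$ near $\ov U$. Note that $r(q)=0$. Choose $\gamma\in C_c^\infty(U)$ with $\gamma\ge0$ and $\gamma(q)>0$, so small that $r+\gamma$ is strictly psh. Put $U_1=\{\gamma>0,\ r+\gamma>0\}$, and choose a real $b\in C_c^\infty(U_1)$ with $b(q)\ne0$.

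For $x\in U$ and $\tau\in T:=\{|\tau|<\delta\}\subset\CC$, write $a=\mathrm{Re}\,\tau$ and set
$$
\tilde r(x,\tau):=r(x)+\big(a+Aa^2-\mu|p(x)|^2\big)b(x)^2 .
$$
If $\mu,\delta>0$ are small and $2A\delta\le1$, the Levi form of $\tilde r$ on a vector $(\xi,\zeta)$ is at least
$$
c|\xi|^2-C|b||\xi||\zeta|+\tfrac A2b^2|\zeta|^2,
$$
with $c,C>0$ independent of $A$. Fix $A$ large, and then $\mu$ and $\delta$, so that $\tilde r$ is psh. Define
$$
\mathcal D:=\big((D\setminus\supp b)\times T\big)\cup\{(x,\tau)\in U\times T:\tilde r<0\},\qquad P(x,\tau):=(p(x),\tau).
$$
The following is proved in the next subsection.

\begin{proposition}\label{P:bump}
The submersion $P:\mathcal D\to S\times T$ is a pseudoconvex family with $K$-positive fibers.
\end{proposition}

By Theorem \ref{T:general}, the fiberwise canonical weight $\Phi$ of $P$ is psh. The fibers depend on $\tau$ only through $a$, so we write $\Phi(x,a)$. The fiber over $(s,\tau)$ contains $D_s$ if $a+Aa^2\le\mu|s|^2$, and equals it in case of equality. So by \eqref{E:monotone},
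\begin{equation}\label{E:compare}
\Phi(x,a)\le\phi(x)\ \text{ if }x\in D\text{ and }a+Aa^2\le\mu|p(x)|^2,\qquad\Phi(\cdot,0)=\phi\ \text{ on }M.
\end{equation}
For $x\in M$, the function $\Phi(x,\cdot)$ is subharmonic in $\tau$, depends only on $a$ and is finite at $0$. It is therefore finite and convex on an interval $(-\delta,a_1)$ with $a_1=a_1(x)>0$.

We claim that $w:=\phi-\Phi(\cdot,-\delta/2)$ is positive on $M$. If not, then $w\equiv0$ by Lemma \ref{L:Schwarz}(b). The fiber of $P$ over $(0,-\delta/2)$ contains $q$. So on a ball $B\subset p^{-1}(0)$ around $q$, the weight $\phi|_{M\cap B}$ is the restriction of a psh function. After shrinking $B$, the Euclidean trace of $\omega_0^{KE}$ is then integrable on $M\cap B$. The ball $B$ contains an open subset of $M$. It also contains an open set on which $r>0$, by the maximum principle. Join these two sets by parallel segments. By Fubini's theorem and the Cauchy--Schwarz inequality, almost every such segment has finite $\omega_0^{KE}$-length up to its first exit from $M$. This contradicts completeness and proves the claim.

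Convexity now gives
\begin{equation}\label{E:convex}
\Phi(x,a)\ge\phi(x)+\frac{2w(x)}\delta\,a\qquad(0\le a<a_1).
\end{equation}
Let $\sigma$ be a disc with $\sigma(0)=x\in M$ and $(p\circ\sigma)'(0)=\eta\neq0$. For small $\epsilon$, take $a=\frac\mu2\epsilon^2|\eta|^2$. Then $(\sigma(t),a)\in\mathcal D$ for $|t|\le\epsilon$, and $a+Aa^2\le\mu|p(\sigma(t))|^2$ for $|t|=\epsilon$. Using \eqref{E:compare}, the plurisubharmonicity of $\Phi$, and \eqref{E:convex}, we get
$$
\frac1{2\pi}\int_0^{2\pi}\phi\big(\sigma(\epsilon e^{i\vartheta})\big)\,d\vartheta\ \ge\ \Phi(x,a)\ \ge\ \phi(x)+\frac{\mu\,w(x)}\delta\,\epsilon^2|\eta|^2 .
$$
The case $\eta=0$ is covered by Theorem \ref{T:psh}. So the theorem holds with $\kappa=\mu w(x)/\delta$. \qed

\subsection{The auxiliary family}

We prove Proposition \ref{P:bump}. Fix a smooth convex function $g$ with $g=0$ on $(-\infty,0]$ and $g'>0$ on $(0,\infty)$. Choose open sets with $\supp b\subset U_3\Subset U_2\Subset U_1$, and $\theta\in C_c^\infty(U_1)$ with $0\le\theta\le1$ and $\theta=1$ on $U_2$.

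Let $N$ be a fiber of $P$. Outside $\supp b$ it coincides with a fiber of $D$. The function $g(r+\gamma)$ vanishes on $N\cap U\setminus\supp\gamma$. It therefore extends by zero to a smooth psh function $h$ on $N$, which is strictly psh on $N\cap U_1$. Let $\chi_0$ be any smooth weight on $K_N$. Then $(1-\theta)\phi+\theta\chi_0+Ch$ is a smooth weight on $K_N$, and it is strictly psh near a given compact set when $C$ is large. So $N$ is $K$-positive.

Now let $L\subset\mathcal D$ be compact. For small $\nu>0$, the function $r_1=\tilde r+\nu\theta$ is psh on $U\times T$ and negative on $L\cap(U\times T)$. The set $E=\{x\in\ov U_2\setminus U_3:r(x)\le-\nu\}$ is compact in $D$. Choose a weakly pseudoconvex $\Omega_0\Subset D$ containing $E$ and the projection of $L\setminus(U_3\times T)$. Choose a smooth psh exhaustion $\psi\ge0$ of $\Omega_0$ that vanishes on $E$. Put
$$
\Omega:=\{(x,\tau)\in(\Omega_0\cup U_2)\times T:\ r_1(x,\tau)<0\text{ if }x\in U\}.
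$$
This set is open, because $r_1=r<0$ at the points of $\Omega_0$ in $\ov U\setminus\supp\theta$, and $L\subset\Omega\subset\mathcal D$.

Define $\psi_1$ on $\Omega$ to be $0$ for $x\in U_2$ and $\psi(x)$ for $x\notin\ov U_3$. The two definitions agree on the overlap, where $x\in E$. Define $\psi_2=g(-\log(-r_1)-C)$ for $x\in U$ and $\psi_2=0$ otherwise. Since $\Omega_0\Subset D$, for large $C$ the function $\psi_2$ vanishes for $x\notin\supp\theta$. Thus $\psi_1+\psi_2-\log(\delta^2-|\tau|^2)$ is smooth and psh on $\Omega$. On each of its sublevel sets, $\tau$ stays in a compact subset of $T$, the point $x$ stays in the union of $\ov U_3$ and a compact subset of $\Omega_0$, and $r_1$ is bounded away from $0$. So it is an exhaustion. \qed

\section{Degeneracy of the curvature form}

This section is devoted to Theorem \ref{T:rigid}. The difficulty is that $\phi$ is only known to be psh, so Schumacher's equation is not directly available.

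\subsection{Proof of Theorem \ref{T:rigid}}

For a product family, $\phi$ is pulled back from the fiber, so one implication is clear. For the other, we pull back and assume that $S=\DD$, that $\phi$ is psh, and that $\sigma$ is a section along which $\phi$ is harmonic. We use two propositions, proved below. In both, $B\subset\CC^n$ is a ball.

\begin{proposition}\label{P:convergence}
Let $(M_k,\omega_k)$ be complete \ke manifolds, each containing a coordinate ball identified with $B$, and let $\phi_k$ be their weights on $B$. Let $\phi$ be the weight of a \ke metric $\omega$ on $B$. Suppose that $\limsup^*\phi_k\le\phi$, and that $\phi_k(z_k)\to\phi(z_0)$ for some $z_k\to z_0\in B$. Then $\phi_k\to\phi$ in $C^\infty_{\rm loc}(B)$.
\end{proposition}

\begin{proposition}\label{P:lift}
Let $\phi(t,z)$ be psh on $\DD\times B$. Suppose that $\phi$ and all its derivatives in $z,\bar z$ are continuous, and that $\MA(\phi(t,\cdot))=e^{\phi(t,\cdot)}$ for every $t$. If $\phi$ is harmonic along the graph of a holomorphic map $\DD\to B$, then there is a holomorphic vector field $\mathcal V=\partial_t+v^\alpha\partial_\alpha$ on $\DD\times B$ with $\iota_{\mathcal V}\ddb\phi=0$.
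\end{proposition}

Let $t_k\to t_0$ in $\DD$. Upper semicontinuity gives $\limsup^*\phi(t_k,\cdot)\le\phi(t_0,\cdot)$ in any product chart. Since $\phi\circ\sigma$ is continuous, Proposition \ref{P:convergence} applies in a chart around $\sigma(t_0)$. It then applies successively in overlapping charts along the connected fiber $D_{t_0}$. Hence $\phi$ and all its fiber derivatives are continuous on $D$.

Let $O\subset D$ be the open set of points near which a field $\mathcal V$ as in Proposition \ref{P:lift} exists. The field is unique, because $\rho$ is positive along the fibers. In product coordinates with $\mathcal V=\partial_t$, we have $\phi_{t\bar\beta}=\phi_{t\bar t}=0$. So $\phi_{\alpha\bar\beta}$, and hence $\phi=\log\MA(\phi)$, is independent of $t$. Thus $\phi$ is smooth on $O$ and harmonic along the integral curves of $\mathcal V$, and the flow of $\mathcal V$ preserves the metrics of the fibers.

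By Proposition \ref{P:lift}, $O$ contains $\sigma(\DD)$. If a product chart meets $O$ at $(t_0,z_0)$, the same proposition, applied to the integral curve through this point, gives $\{t_0\}\times B\subset O$. As the fibers are connected, $O=D$. The kernel of $\rho$ is spanned by $\mathcal V$, so $\sigma$ is an integral curve.

Let $B_t(R)\subset D_t$ be the metric ball of radius $R$ around $\sigma(t)$. By completeness, $\ov{B_{t_0}(R)}$ is compact, so the flow is defined on it for $t$ near $t_0$. The flow is injective and takes geodesics from $\sigma(t_0)$ to geodesics from $\sigma(t)$. It therefore maps $B_{t_0}(R)$ biholomorphically onto $B_t(R)$. Since $\DD$ is simply connected, these local trivializations combine to a biholomorphism $B_0(R)\times\DD\to\bigcup_tB_t(R)$. Letting $R\to\infty$ gives $D\cong D_0\times\DD$. \qed

\subsection{Convergence of the metrics}

We use Anderson's regularity theorem. The form below follows from \cite[Theorem 3.2]{Anderson}, the Bishop--Gromov inequality and elliptic regularity.

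\begin{theorem}[Anderson]\label{T:Anderson}
In each dimension there is $\epsilon_0>0$ with the following property. Suppose that a complete Einstein manifold has $|\mathrm{Ric}|\le\epsilon_0r^{-2}$, and that the volume of the ball $B(x,r)$ is at least $1-\epsilon_0$ times that of the Euclidean $r$-ball. Then on $B(x,\epsilon_0r)$ the curvature is bounded by $(\epsilon_0r)^{-2}$ and the injectivity radius is at least $\epsilon_0r$.
\end{theorem}

\begin{proof}[Proof of Proposition \ref{P:convergence}]
\emph{Step 1: convergence in $L^1$.} Every subsequence of $(\phi_k)$ has a further subsequence converging in $L^1_{\rm loc}$ to its relaxed limit $u$. This is a subsolution with $u\le\phi$ and $u(z_0)=\phi(z_0)$, so $u=\phi$ by Lemma \ref{L:Schwarz}(b). Hence $\phi_k\to\phi$ in $L^1_{\rm loc}$. The eigenvalues $\lambda_j$ of $\omega_k$ with respect to $\omega$ satisfy
$$
0\le\sum_j(\lambda_j-1-\log\lambda_j)=\Delta_\omega(\phi_k-\phi)-(\phi_k-\phi).
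$$
The right side tends to $0$ as a distribution, and so in $L^1_{\rm loc}$, being nonnegative. Therefore $\omega_k\to\omega$ in $L^1_{\rm loc}$. Since $\phi_k$ is locally bounded above, also $e^{\phi_k}\to e^\phi$ in $L^1_{\rm loc}$.

\emph{Step 2: a curvature bound.} Fix $z_*\in B$, and take affine coordinates in which the metric $\omega$ is Euclidean at $z_*$. Let $B_r$ denote Euclidean balls around $z_*$, and let $d_k$ and $B_k(\cdot,\cdot)$ denote the distance and the balls of $M_k$. Let $\ell_k(x,z)$ and $\ell(x,z)$ be the lengths of the segment $[x,z]$ for $\omega_k$ and $\omega$. Then
$$
|\ell_k-\ell|(x,z)\le C|x-z|\int_0^1|\omega_k-\omega|^{1/2}\big((1-\tau)x+\tau z\big)\,d\tau .
$$
Integrate first in $x$ for $\tau\le1/2$, and first in $z$ for $\tau\ge1/2$. This shows that $\ell_k\to\ell$ in $L^1(B_{2r}\times B_{2r})$ for small $r$. By Fubini's theorem there are points $x_k\to z_*$ such that
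\begin{equation}\label{E:length}
d_k(x_k,\cdot)\le\ell_k(x_k,\cdot)\longrightarrow\ell(z_*,\cdot)\quad\text{in measure on }B_{2r}.
\end{equation}
So $B_k(x_k,r)$ contains $\{z\in B_{2r}:\ell(z_*,z)<r\}$ up to a set whose measure tends to $0$. The volume forms converge in $L^1$. Hence, for a small fixed $r$ and all large $k$, Theorem \ref{T:Anderson} applies to $B_k(x_k,r)$.

By Hessian comparison we obtain $r_0\in(0,1)$ and $C$, independent of $k$, with the following property. If $d_k(x_k,a)\le r_0$, then $f=d_k(a,\cdot)$ satisfies
\begin{equation}\label{E:Hessian}
C^{-1}\omega_k\le\ddb f^2\le C\omega_k,\qquad\ddb\log f\ge-C\omega_k\qquad\text{on }B_k(a,3r_0).
\end{equation}
The last inequality follows from $\nabla^2(f^2/2)=g_k+O(f^2)$, where $g_k$ is the Riemannian metric.

\emph{Step 3: comparison of balls.} Choose $r_1\le r$ with $\ell(z_*,\cdot)<r_0/2$ on $B_{2r_1}$. We claim that $B_{r_1}\subset B_k(x_k,r_0)$ for large $k$. Otherwise, along a subsequence, there are $a_k\in B_{r_1}$ with $d_k(x_k,a_k)=r_0$. Put
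$$
h_k=\theta\big(d_k(a_k,\cdot)\big)\log d_k(a_k,\cdot)\le0,
$$
where $\theta\ge0$ is a fixed cut-off function, equal to $1$ near $0$ and vanishing on $[r_0/4,\infty)$. By \eqref{E:Hessian}, $C'\phi_k+h_k$ is psh on $B$ for a fixed constant $C'$, and its Lelong number at $a_k$ is $1$. By \eqref{E:length}, $h_k=0$ on $B_{2r_1}$ outside a set whose measure tends to $0$. So $C'\phi_k+h_k\to C'\phi$ in measure, and hence in $L^1_{\rm loc}(B_{2r_1})$, by compactness of psh functions. Lelong numbers are upper semicontinuous jointly in the function and the point. This contradicts the smoothness of $\phi$.

\emph{Step 4: conclusion.} Let $a\in B_{r_1/2}$. By Step 3 and \eqref{E:Hessian}, the function $\log d_k(a,\cdot)+C^2d_k(x_k,\cdot)^2$ is psh on $B_{r_1}$ and uniformly bounded above, with a logarithmic pole at $a$. It is thus at most $\log|z-a|+C''$. So $d_k(a,z)\le e^{C''}|z-a|$, and $\omega_k$ is uniformly bounded above on $B_{r_1/2}$. Together with Step 1, this bounds $\phi_k$ in $C^1$ near $z_*$. The equation $\MA(\phi_k)=e^{\phi_k}$ is then uniformly elliptic. The complex Evans--Krylov estimate \cite{Wang} and Schauder theory bound all derivatives near $z_*$.
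\end{proof}

\subsection{The horizontal lift}

\begin{proof}[Proof of Proposition \ref{P:lift}]
The field $\mathcal V$ is unique, so we may work locally in $t$ and on relatively compact balls in $B$. After a translation of $z$ depending holomorphically on $t$, we may assume that $\phi(t,0)$ is harmonic. Take balls $0\in B_1\Subset B_2\Subset B_3\Subset B$. Below, subscripts denote derivatives and $\partial^I$ is any derivative in $z,\bar z$.

A locally bounded psh function lies in $W^{1,2}_{\rm loc}$. So $G(t):=\int_{B_3}|\phi_t(t,z)|^2d\lambda(z)$ is locally integrable. The difference $w=\phi(t+\tau,\cdot)-\phi(t,\cdot)$ solves a homogeneous linear elliptic equation whose coefficients are uniformly elliptic and bounded in every $C^k(B_3)$. Therefore, for almost every $t$,
\begin{equation}\label{E:difference}
\|w\|^2_{C^k(B_2)}\le C_k\|w\|_{L^2(B_3)}^2\le C_k'|\tau|^2\int_0^1G(t+s\tau)\,ds.
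\end{equation}
Letting $\tau\to0$, we get $|\partial^I\phi_t|^2\le C_IG(t)$ on $B_2$.

Put $\Delta=\phi^{\bar\beta\alpha}(t,\cdot)\partial_\alpha\partial_{\bar\beta}$. Taylor expansion of $\log\det$ gives $\Delta w-w=Q$ with $\|Q\|_{C^k(B_2)}\le C_k\|w\|^2_{C^{k+2}(B_2)}$. Let $m_\epsilon(t,\cdot)$ be the mean of $w$ over $|\tau|=\epsilon$. Then $m_\epsilon\ge0$ and $m_\epsilon(t,0)=0$, and $\Delta m_\epsilon-m_\epsilon$ is the mean of $Q$. The inhomogeneous Harnack inequality, Schauder estimates and \eqref{E:difference} yield
$$
\|m_\epsilon(t,\cdot)\|_{C^k(B_1)}\le C_k\epsilon^2G_\epsilon(t),
$$
where $G_\epsilon$ is an average of translates of $G$ and tends to $G$ in $L^1_{\rm loc}$. Since $\epsilon^{-2}m_\epsilon\to\phi_{t\bar t}$ as distributions, the measure $\phi_{t\bar t}$ is a function, and on $B_1$
\begin{equation}\label{E:second}
|\partial^I\phi_{t\bar t}|\le C_IG(t),\qquad0\le\phi_{t\bar t}\le CG(t)|z|.
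\end{equation}

So $\phi_t(t,\cdot)$ and $\phi_{t\bar t}(t,\cdot)$ are smooth for almost every $t$. The product rule for $\partial_{\bar t}(fg)$ is valid when $f\in W^{1,2}\cap L^\infty$, $g\in L^2$ and $g_{\bar t}\in L^1$, as one sees by mollifying $g$. We may thus differentiate $\log\MA(\phi)=\phi$ twice. For almost every $t$ we obtain, with norms taken in the metric of the fiber,
$$
\Delta\phi_t=\phi_t,\qquad\Delta\phi_{t\bar t}=\phi_{t\bar t}+|\phi_{t\alpha\bar\beta}|^2 .
$$
Put $v^\alpha=-\phi^{\bar\beta\alpha}\phi_{t\bar\beta}$ and $c=\phi_{t\bar t}+v^\alpha\phi_{\alpha\bar t}=\phi_{t\bar t}-|\bar\partial_z\phi_t|^2$. As the Ricci curvature is $-1$ and $\Delta\phi_t=\phi_t$, Bochner's formula gives
$$
\Delta|\bar\partial_z\phi_t|^2=|\phi_{t\alpha\bar\beta}|^2+|\bar\partial_zv|^2+|\bar\partial_z\phi_t|^2.
$$
Subtracting, we recover the equation of Schumacher \cite{Schumacher}:
$$
-\Delta c+c=|\bar\partial_zv|^2\qquad\text{for almost every }t.
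$$
Here $c\ge0$ because $\phi$ is psh, and $c(t,0)=0$ by \eqref{E:second}. By the strong maximum principle, $c=0$ and $\bar\partial_zv=0$ on $B_1$ for almost every $t$. The product rule then gives
$$
\partial_{\bar t}v^\alpha=-\phi^{\bar\beta\alpha}\big(\phi_{t\bar t\bar\beta}+v^\gamma\phi_{\gamma\bar t\bar\beta}\big)=-\phi^{\bar\beta\alpha}\partial_{\bar\beta}c=0 .
$$
So $v\in L^2_{\rm loc}$ is holomorphic. The definition of $v$ and the identity $c=0$ together say that $\iota_{\mathcal V}\ddb\phi=0$.
\end{proof}

\section{Extension of the curvature form}

We prove Theorem \ref{T:ext} under the weaker assumption that $D_y$ is $K$-positive for $y\notin W$. In this version $\phi|_{D_y}$ is the canonical weight, and the alternative $\phi\equiv-\infty$ is allowed.

Since $p$ is a submersion on a dense open set, $p^{-1}(W)$ is locally pluripolar. A psh extension is therefore unique, and we may work locally on $S$. So let $S$ be a ball, and exhaust $D$ by weakly pseudoconvex open sets $\Omega_1\Subset\Omega_2\Subset\cdots$.

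Let $S_j$ be the set of $y$ such that, near $\ov\Omega_j\cap D_y$, the map $p$ is a submersion and $K_{D_y}$ has a smooth strictly psh weight. As at the start of Section \ref{S:iteration}, $S_j$ is open. It contains $S\setminus W$, so $E_j:=\Omega_j\setminus p^{-1}(S_j)$ is closed and locally pluripolar in $\Omega_j$. By Theorem \ref{T:general}, the canonical weights of the fibers $\Omega_{j,y}$ form a psh weight $\phi_j$ on $\Omega_j\setminus E_j$.

Near a point of $\Omega_j$, write
$$
p^*(ds^1\wedge\dots\wedge ds^d)=f\,\Theta,
$$
where $f$ is a local equation of $R$ and the holomorphic $d$-form $\Theta$ vanishes only on an analytic set $Z$ of codimension at least two. The function $\phi_j-\log|f|^2$ is psh outside $E_j$. We claim that it is locally bounded above near every point outside $Z$.

Where $p$ is a submersion, $\Theta$ is decomposable and its kernel is the integrable bundle $\ker dp$. By continuity, $\ker\Theta$ is an integrable subbundle of rank $n$ on the whole complement of $Z$. So around each point outside $Z$ there is a chart $B\times B'\Subset\Omega_j$, with coordinates $(z,\tau)\in\CC^n\times\CC^d$, in which $p$ depends only on $\tau$. Its Jacobian $J(\tau)$ is $f$ times a unit. Outside $E_j$, the frame $dz\wedge d\tau/p^*ds$ of $K_{D/S}$ restricts to $J^{-1}dz$ on the fibers, and each plaque $B\times\{\tau\}$ is an open subset of a fiber. Lemma \ref{L:Schwarz}(a) on the plaques gives, in this frame,
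$$
\phi_j(z,\tau)\le\phi_B(z)+\log|J(\tau)|^2,
$$
which proves the claim.

Closed pluripolar sets are removable for psh functions that are locally bounded above \cite[I.5.24]{Demailly}. Analytic sets of codimension at least two are removable for all psh functions \cite{GR}. Hence $\phi_j-\log|f|^2$ extends to a psh function, first across $E_j\setminus Z$ and then across $Z$.

By \eqref{E:monotone} the extended weights decrease with $j$ outside a pluripolar set, and hence everywhere. Their limit $\phi$ restricts to $\phi_{D_y}$ for each $y\notin W$, and $\phi-\log|f|^2$ is psh. If some nonempty fiber $D_y$ with $y\notin W$ has a complete \ke metric, then $\phi\not\equiv-\infty$. The Poincar\'e--Lelong formula now gives $\rho\ge2\pi[R]$. \qed

\begin{remark}\label{R:Stein}
Let $D$ be a connected Stein manifold and $p:D\to S$ any holomorphic map of rank $d$ at some point. The critical values lie in a countable union of submanifolds of positive codimension, so they form a locally pluripolar set. The regular fibers are Stein, hence $K$-positive. Thus the canonical weights of the regular fibers always extend to a psh weight on $K_{D/S}$, possibly identically $-\infty$.

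For example, $\phi_{\CC^n}\equiv-\infty$ by the Schwarz lemma on large balls. So if one nonempty regular fiber has a \ke metric, then the regular values with $D_y\cong\CC^n$ form a locally pluripolar set.
\end{remark}

\end{document}
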